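\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\renewcommand\leq{\leqslant}
\renewcommand\geq{\geqslant}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\PN}{\PP^N}
\newcommand{\Pv}{(\PP^N)^{\vee}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\RG}{R\Gamma}
\newcommand{\Step}[1]{\par\smallskip\noindent\emph{Step #1.}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Supp}{SS}
\DeclareMathOperator{\PSS}{\PP SS}
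\DeclareMathOperator{\Rad}{Rad}

\title[Reflexivity of dual defective varieties]
{Reflexivity of dual defective varieties in arbitrary characteristic,
and its applications to Gauss maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a smooth projective variety whose dual variety is not a
hypersurface is reflexive, in every characteristic. More generally, a projective
variety of positive dual defect is reflexive unless its general contact locus
meets the singular locus in a divisor. The proof rests on a purity theorem for
singular supports of \'etale sheaves. For smooth varieties we obtain, with no
separability hypothesis:
(1) linearity of positive-dimensional general fibers of all higher Gauss maps;
(2) Landman's parity theorem;
(3) in odd characteristic, a criterion for reflexivity by tame ramification.
\end{abstract}

\maketitle

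\section{Introduction}

Let $X \subsetneq \PN$ be a projective variety of dimension $n$ over an
algebraically closed field of characteristic $p \geq 0$. Its \emph{conormal
variety} $C(X) \subset \PN \times \Pv$ is the closure of the set of pairs $(x,H)$
such that $x$ is a smooth point of $X$ and the hyperplane $H$ contains the
embedded tangent space $\TT_xX$. The image of $C(X)$ in $\Pv$ is the \emph{dual
variety} $X^*$, and the fiber $Z_H \subset X$ of $C(X)$ over $H \in X^*$ is the
\emph{contact locus} of $H$. A general contact locus has dimension
\[
 \delta = \delta(X) := N-1-\dim X^*,
\]
the \emph{dual defect} of $X$. One calls $X$ \emph{reflexive} if $C(X) = C(X^*)$.

Every variety is reflexive if $p=0$. If $p>0$, reflexivity is equivalent to
separability of $C(X) \to X^*$ by the Monge--Segre--Wallace criterion
\cite[(2.4)]{HK}, and it fails even for smooth plane curves \cite{Wallace}.
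For this reason the structure theory of contact loci in positive characteristic
has been developed under separability hypotheses. We show that, when contact
loci have positive dimension, these hypotheses hold automatically unless $X$ has
enough singularities. The main theorem is Theorem~\ref{thm:main}, and we describe
it and its consequences below. We use the convention $\dim \emptyset = -1$.

\subsection{Reflexivity of dual defective varieties}

\begin{thm}[= Theorem~\ref{thm:main}]\label{intro:main}
Assume that $\delta>0$ and that
\[
 \dim (Z_H \cap \Sing X) \leq \delta-2
\]
for general $H \in X^*$. Then $X$ is reflexive. In particular, every smooth
projective variety whose dual variety is not a hypersurface is reflexive.
\end{thm}

There is no restriction on the characteristic; $p=2$ is allowed. It follows that
a non-reflexive variety satisfies
\[
 \delta(X) \leq \dim \Sing X + 1
\]
(Corollary~\ref{cor:bound}). Cones over Fermat hypersurfaces attain this bound.
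It may be compared with Zak's bound $\dim \Sing X+1$ for the dimension of the
fibers of the Gauss map \cite[I, 2.3]{Zak}.

Reflexivity had been decided for particular classes, for example for Segre
varieties by Kaji \cite{Kaji}. The general theory of smooth varieties with
$\delta>0$ is due to Landman and Ein \cite{Ein}. To our knowledge, its versions in
positive characteristic take reflexivity as a hypothesis; see \cite{Kleiman}, and
the classification of varieties with smooth duals in the recent work of Fedorov
\cite{Fedorov}. By Theorem~\ref{intro:main}, this hypothesis can be deleted from
any statement about smooth varieties with $\delta>0$.

\subsection{Linearity of contact loci and the parity theorem}

For $n \leq m \leq N-1$, let $\gamma_m$ be the $m$-th Gauss map of $X$ in the
sense of Zak. Its fibers are the contact loci of tangent $m$-planes
(Definition~\ref{def:gauss}).

\begin{thm}[= Corollaries~\ref{cor:gauss} and \ref{cor:parity}]
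Let $X$ be smooth. Then the following holds.
\begin{enumerate}
\item[(a)] Each $\gamma_m$ is either generically finite onto its image, or
separable with linear general fibers.
\item[(b)] If $\delta>0$, then $n \equiv \delta \pmod 2$, and $X$ is covered by
free lines of anticanonical degree $(n+\delta+2)/2$.
\end{enumerate}
\end{thm}

Kleiman and Piene \cite[pp.~108--109]{KP} proved linearity of general contact
loci for reflexive varieties. Furukawa \cite{Furukawa} proved it for the ordinary
Gauss map $\gamma_n$ when $\gamma_n$ is separable, and Furukawa and Ito \cite{FI2}
proved it for every separable $\gamma_m$. For singular varieties separability
cannot be dropped: Fukasawa \cite{Fukasawa} constructed non-linear Gauss fibers
(see also \cite{FI1} and Example~\ref{ex:conic}). Assertion (a) shows that
positive-dimensional examples of this kind do not exist on smooth varieties, for
any $m$. Assertion (b) contains Landman's parity theorem in every characteristic.

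When $\delta=0$, smooth varieties need not be reflexive. For $p \neq 2$ we show
that they are reflexive exactly when the cohomology of their hyperplane sections
is tamely ramified along $X^*$ (Proposition~\ref{prop:tame}).

\subsection{Purity for singular supports}

Beilinson \cite{Beilinson} attached to a constructible complex $F$ on a smooth
variety $V$ its singular support $\Supp(F) \subset T^*V$. For $p>0$, the
components of $\Supp(F)$ need not be conormal bundles, as Deligne observed (see
\cite[1.3]{Beilinson}). Theorem~\ref{intro:main} is deduced from the following
restriction on such components. The \emph{base} of a component is its image in
$V$.

\begin{thm}[= Theorem~\ref{thm:purity}]\label{intro:purity}
Let $C$ be an irreducible component of $\Supp(F)$ whose base $B$ has codimension
at least two. Assume that, over the generic point of $B$, the component $C$ meets
the other components only in the zero section. Then $C$ is the closure of the
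conormal bundle of the smooth locus of $B$.
\end{thm}

If $F$ is locally constant outside $B$, this follows from the Zariski--Nagata
purity theorem; compare Zhou \cite[Lemma~5.14]{Zhou}. In
Theorem~\ref{intro:purity}, however, $F$ may be wildly ramified along divisors
containing $B$. We separate the part of $F$ responsible for $C$ from the rest,
and apply Zariski--Nagata purity to that part alone. The construction is a form
of nearby cycles over a general base, in the sense of Deligne (see
\cite{Orgogozo}).

The link with duality is the Radon transform, following Brylinski
\cite{Brylinski} and Beilinson. The Radon transform of the constant sheaf of $X$
is a complex on $\Pv$, and $C(X)$ is a component of its projectivized singular
support, with base $X^*$. To say that this component is conormal to its base is
to say that $X$ is reflexive.

\medskip
The plan of the paper is the following. In \S\ref{sec:purity} we recall what we
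need about singular supports and prove Theorem~\ref{intro:purity}. In
\S\ref{sec:main} we prove the main theorem and show that it is sharp. In
\S\ref{sec:appl} we give the applications.

\section{Purity for singular supports}\label{sec:purity}

In this section we work with \'etale sheaves of $\Lambda$-modules, where
$\Lambda = \mathbb{F}_\ell$ for a fixed prime $\ell \neq p$. We write $D(V)$ for
the bounded derived category of constructible sheaves on $V$. A complex is called
\emph{locally constant}, or \emph{constant}, if its cohomology sheaves are. The
strict localization of $V$ at a geometric point $t$ is denoted by $V_{(t)}$.

\subsection{Singular supports and the Radon transform}

Let $V$ be a smooth variety.

\begin{defn}\label{def:acyclic}
Let $g$ be a function defined near a closed point $v \in V$. Let $\bar\eta$ be the
spectrum of a separable closure of the function field of $\Aff^1_{(g(v))}$, and
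set
\[
 U_g := V_{(v)} \times_{\Aff^1_{(g(v))}} \bar\eta .
\]
We say that $g$ is \emph{$F$-acyclic at $v$} if $F_v \to \RG(U_g,F)$ is an
isomorphism.
\end{defn}

If $g$ is smooth at $v$ and $F$ is locally constant, then $g$ is $F$-acyclic at
$v$, by local acyclicity of smooth morphisms.

For $F \in D(V)$, let $\PSS(F) \subset \PP(T^*V)$ be the set of lines contained in
$\Supp(F)$. Let
\[
 Q := \{\, (x,H) \mid x \in H \,\} \subset \PN \times \Pv ,
\]
with projections $\rho: Q \to \PN$ and $\pi: Q \to \Pv$. We identify $Q$ with
$\PP(T^*\PN)$ by sending $(x,H)$ to the conormal line of $H$ at $x$. In the same
way we identify $Q$ with $\PP(T^*\Pv)$. The \emph{Radon transform} of
$F \in D(\PN)$ is
\[
 \Rad(F) := R\pi_*\rho^*F \in D(\Pv).
\]
We use the following results.

\begin{enumerate}
\item[(S1)] $\Supp(F)$ is closed, conical and of pure dimension $\dim V$, and it
is compatible with \'etale pull-back. It lies in the zero section if and only if
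$F$ is locally constant. In a distinguished triangle, the singular support of each
term lies in the union of those of the other two. For a smooth closed subvariety
$W \subset V$, we have $\Supp(\Lambda_W) = T^*_WV$
\cite[Theorems~1.3, 1.4, Lemmas~2.1, 2.5]{Beilinson}.

\item[(S2)] $\Supp(F)$ is the closure of the set of points $(v,dg(v))$, where $v$
is a closed point and $g$ is a function near $v$ which is not $F$-acyclic at $v$
\cite[Theorem~1.5]{Beilinson}.

\item[(S3)] For $F \in D(\PN)$, we have $\PSS(\Rad F) = \PSS(F)$ in $Q$. Outside
this subset, $\pi$ is universally locally acyclic relative to $\rho^*F$. Every
object of $D(\Pv)$ is the target of a morphism from some $\Rad(F)$ with locally
constant cone \cite[1.6.1, Lemma~3.3, 3.5]{Beilinson}.

\item[(S4)] Let $f: Y \to S$ be universally locally acyclic relative to
$G \in D(Y)$. Let $\alpha: S' \to S$ be a morphism of noetherian schemes, and let
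$a: Y' \to Y$ and $f': Y' \to S'$ be the projections of $Y' = Y \times_S S'$. Then,
for every bounded below complex $M$ on $S'$, the natural map
\[
 G \otimes f^*R\alpha_*M \longrightarrow Ra_*(a^*G \otimes f'^*M)
\]
is an isomorphism \cite[Th.~finitude, Appendice, 2.10]{SGA4h}.

\item[(S5)] The projection $V \times \Aff^1 \to \Aff^1$ is universally locally
acyclic relative to the pull-back of any object of $D(V)$
\cite[Th.~finitude, 2.16]{SGA4h}.
\end{enumerate}

\subsection{A criterion for local acyclicity}

\begin{prop}\label{prop:local}
Let $V$ be a smooth variety, let $E \in D(V)$, and let $B \subset V$ be a smooth
closed subvariety of codimension at least two. Assume the following.
\begin{enumerate}
\item[(a)] $E|_B$ is locally constant.
\item[(b)] $\PSS(E)$ is the disjoint union of two closed subsets $T_1$ and $T_2$,
and $T_1$ lies over $B$.
\end{enumerate}
Let $g$ be a function near a closed point $v \in B$ such that
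$dg(v) \notin T^*_BV$ and $[dg(v)] \in T_1$. Then $g$ is $E$-acyclic at $v$.
\end{prop}

\begin{proof}
The assumption $dg(v) \notin T^*_BV$ means that $g$ and $g|_B$ are smooth at $v$.
The conclusion depends only on the strict localization at $v$. Neither the
hypotheses nor the conclusion change if $E$ is modified by a morphism with locally
constant cone. The proof has four steps.

\Step{1} \emph{Reduction to a Radon transform.}
Let $N := \dim V \geq 2$. We may assume that $V$ is affine, and we take a
projective closure $\bar V$. Let $D \subsetneq \bar V$ be a closed subset
containing $\bar V \setminus V$, outside which $E$ is locally constant.

The quadrics through $v$ embed $\bar V \setminus \{v\}$ and generate the maximal
ideal of $v$. By Bertini's theorem, $N$ general such quadrics $q_1,\dots,q_N$ cut
out on $\bar V$ a finite reduced scheme, which contains $v$ and has no other point
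on $D$. Take a quadric $q_0$ not meeting this scheme. Then
$f = (q_0:\dots:q_N)$ is a finite morphism from $\bar V$ to a projective $N$-space,
which we regard as $\Pv$. It is \'etale at all points over $f(v)$, and it
identifies $V_{(v)}$ with the strict localization of $\Pv$ at $f(v)$. On this
strict localization, the direct image under $f$ of the extension of $E$ by zero
is the direct sum of $E$ and a constant complex.

By (S1) and (S3), we may therefore assume that $v \in \Pv$, that $E = \Rad(F)$ for
some $F \in D(\PN)$, and that $B$, $T_1$, $T_2$ and $g$ are given on an \'etale
neighborhood of $v$.

Let $S$ be the strict localization of $\Pv$ at $v$, and let
$Y := Q \times_{\Pv} S = \PP(T^*S)$. We keep the names $B$, $T_1$, $T_2$, $E$ and
$\pi: Y \to S$ for the base changes to $S$. Let $G$ be the pull-back of $F$ to
$Y$, so that $E = R\pi_*G$. By (S3),
\begin{equation}\label{eq:ula}
 \text{$\pi$ is universally locally acyclic relative to $G$ on
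 $Y \setminus (T_1 \cup T_2)$.}
\end{equation}

\Step{2} \emph{Splitting of $E$.}
Let $i: Y_0 \hookrightarrow Y$ be the closed fiber of $\pi$. We define open
subsets of $Y_0$ by
\[
 O_1 := Y_0 \setminus T_2, \qquad O_2 := Y_0 \setminus T_1, \qquad
 O_{12} := O_1 \cap O_2 .
\]
By (b), we have $Y_0 = O_1 \cup O_2$. Let $U$ be an affine \'etale $S$-scheme, or
a cofiltered limit of such, and let $j_U: Y \times_S U \to Y$ be the projection.
For an open subset $O \subset Y_0$, we set
\[
 \Phi_O(U) := \RG\bigl(O,\ i^*Rj_{U*}j_U^*G\bigr).
\]
This takes cofiltered limits in $U$ to colimits. We have $\Phi_O(S) = \RG(O,G)$.
The proper base change theorem gives
\begin{equation}\label{eq:pbc}
 \Phi_{Y_0}(U) = \RG(Y \times_S U, G) = \RG(U,E),
\end{equation}
and there is a Mayer--Vietoris triangle
\begin{equation}\label{eq:mv}
 \Phi_{Y_0}(U) \longrightarrow \Phi_{O_1}(U) \oplus \Phi_{O_2}(U)
 \longrightarrow \Phi_{O_{12}}(U) \xrightarrow{\ +1\ } .
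\end{equation}

We make these constructions functorial on the level of complexes. Fix an
injective resolution $I$ of $G$. For $U$ affine \'etale over $S$, represent
$\Phi_O(U)$ by the total complex of sections over $O$ of the Godement resolution
of $i^*j_{U*}j_U^*I$. Then $\Phi_O$ is a complex of presheaves on $S$, and
\eqref{eq:mv} comes from a short exact sequence of such complexes.

Let $E_1$, $E_2$ and $E_{12}$ be the sheafifications of $\Phi_{O_1}$, $\Phi_{O_2}$
and $\Phi_{O_{12}}$. The sheafification of $\Phi_{Y_0}$ is $E$, by \eqref{eq:pbc}.
We obtain a distinguished triangle on $S$,
\begin{equation}\label{eq:split}
 E \longrightarrow E_1 \oplus E_2 \longrightarrow E_{12} \xrightarrow{\ +1\ },
\end{equation}
together with a morphism from \eqref{eq:mv} to $\RG(U,-)$ of \eqref{eq:split}.
For a geometric point $t$ of $S$ we have $(E_1)_t = \Phi_{O_1}(S_{(t)})$, and
similarly for $E_2$ and $E_{12}$.

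By \eqref{eq:ula} and (S4), the map
$\Phi_{O_{12}}(S) \to \Phi_{O_{12}}(S_{(t)})$ is an isomorphism for every $t$.
Thus $E_{12}$ is the constant complex with value $\RG(O_{12},G)$. It follows from
\eqref{eq:split} and (a) that $E_1 \oplus E_2$ is bounded, constructible and
constant on $B$. The same is then true of its direct summand $E_1$.

\Step{3} \emph{$E_1$ is constant on $S \setminus B$.}
Let $t$ be a geometric point of $S \setminus B$, and let $t'$ be a geometric point
of $S_{(t)}$. Consider
\[
 S_{(t')} \xrightarrow{\ \beta\ } S_{(t)} \xrightarrow{\ \alpha\ } S,
\]
and let $b$ and $a$ be the base changes of $\beta$ and $\alpha$ by $\pi$. On
$Y \times_S S_{(t)}$ we write $G$ for $a^*G$ and $\pi$ for the second projection.
The specialization map $(E_1)_t \to (E_1)_{t'}$ is obtained by applying
$\RG(O_1, i^*Ra_*(-))$ to the composite
\begin{equation}\label{eq:factor}
 G \longrightarrow G \otimes \pi^*R\beta_*\Lambda \longrightarrow Rb_*b^*G .
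\end{equation}
We show that this functor kills the cones of both arrows.

By \eqref{eq:ula} and (S4), the cone of the second arrow is supported on
$a^{-1}(T_1 \cup T_2)$. Since $t \notin B$, the image of $\alpha$ does not meet
$B$, and so $a^{-1}(T_1) = \emptyset$. Hence $Ra_*$ of this cone is supported on
the closed set $T_2$, and it vanishes on $O_1$.

The cone of the first arrow is $G \otimes \pi^*M$, where $M$ is the cone of
$\Lambda \to R\beta_*\Lambda$. Since $S_{(t)}$ and $S_{(t')}$ are strictly local,
\[
 M_t = \RG(S_{(t)},M) = 0 .
\]
Set $A := i^*Ra_*(G \otimes \pi^*M)$. By \eqref{eq:ula} and (S4), the stalk of $A$
at a point $y \in O_{12}$ is $G_y \otimes \RG(S_{(t)},M) = 0$. Next, let $Y_t$ be
the fiber of $\pi$ over $t$. Proper base change over $S$ and over $S_{(t)}$ gives
\[
 \RG(Y_0,A) = \RG(Y \times_S S_{(t)},\ G \otimes \pi^*M)
 = \RG(Y_t,\ G \otimes M_t) = 0 .
\]
The Mayer--Vietoris triangle for $A$ now yields
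$\RG(O_1,A) \oplus \RG(O_2,A) = 0$. In particular $\RG(O_1,A)=0$.

Thus all specialization maps of $E_1$ on $S \setminus B$ are isomorphisms. As
$E_1$ is constructible, it is locally constant on $S \setminus B$. Now $S$ is
regular and strictly local, and $\codim B \geq 2$. Hence $S \setminus B$ is simply
connected by the Zariski--Nagata theorem \cite[X, \S3]{SGA1}, and $E_1$ is
constant on $S \setminus B$.

\Step{4} \emph{Acyclicity of $g$.}
By Steps 2 and 3, each cohomology sheaf of $E_1$ is an extension of a sheaf
$\Lambda_B^{\oplus r}$ by a sheaf
$\ker(\Lambda_S \to \Lambda_B)^{\oplus r'}$. Since $g$ and $g|_B$ are smooth at
$v$, the function $g$ is acyclic at $v$ for $\Lambda_S$ and for $\Lambda_B$. It is
therefore acyclic at $v$ for $E_1$ and for $E_{12}$.

Let $U := U_g$ as in Definition~\ref{def:acyclic}. We claim that
\begin{equation}\label{eq:three}
 \Phi_O(S) \longrightarrow \Phi_O(U)
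\end{equation}
is an isomorphism for $O = O_2$, $O_{12}$ and $O_1$.

Let $y = (x,v)$ be a closed point of $O_2$. The fiber of $\rho$ through $y$ is the
hyperplane of $\Pv$ dual to $x$, and its conormal line at $v$ is the point
$y \in \PP(T^*_v\Pv)$. We have $y \neq [dg(v)]$, because $[dg(v)] \in T_1$. Hence
$g \circ \pi$ is smooth at $y$ on this fiber, so the morphism $(\rho, g \circ \pi)$
to $\PN \times \Aff^1$ is smooth at $y$. By (S5), the function $g \circ \pi$ is
$G$-acyclic at $y$. This says that $G \to Rj_{U*}j_U^*G$ is an isomorphism at $y$.
The claim follows for $O_2$ and for its open subset $O_{12}$.

Now consider the morphism from \eqref{eq:mv} to $\RG(U,-)$ of \eqref{eq:split}. It
is an isomorphism on the first term, by \eqref{eq:pbc}. For the third term,
consider
\[
 (E_{12})_v = \Phi_{O_{12}}(S) \longrightarrow \Phi_{O_{12}}(U)
 \longrightarrow \RG(U,E_{12}).
\]
The first arrow is an isomorphism by what we have just shown. The composite is an
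isomorphism because $g$ is $E_{12}$-acyclic. Hence the second arrow is an
isomorphism. So the morphism of triangles is also an isomorphism on the middle
term, and in particular $\Phi_{O_1}(U) \simeq \RG(U,E_1)$. Since $g$ is
$E_1$-acyclic, the right hand side is $(E_1)_v = \Phi_{O_1}(S)$. This proves the
claim for $O_1$.

By \eqref{eq:mv}, the map \eqref{eq:three} is then an isomorphism for $O = Y_0$.
By \eqref{eq:pbc}, this map is $E_v \to \RG(U_g,E)$.
\end{proof}

\subsection{Components with base of codimension at least two}

\begin{thm}\label{thm:purity}
Let $V$ be a smooth variety and let $E \in D(V)$. Let $C$ be an irreducible
component of $\Supp(E)$ whose base $B$ has codimension at least two. Assume that,
over the generic point of $B$, the component $C$ meets the other components only
in the zero section. Then $C$ is the closure of the conormal bundle of the smooth
locus of $B$.
\end{thm}

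\begin{proof}
Let $T_1 \subset \PP(T^*V)$ be the projectivization of $C$, and let $T_2$ be that
of the union of the other components. The image of $T_1 \cap T_2$ in $V$ is a
proper closed subset of $B$. After removing a proper closed subset of $B$ from
$V$, we may assume that $T_1 \cap T_2 = \emptyset$, that $B$ is smooth, and that
$E|_B$ is locally constant.

Suppose that $C \neq T^*_BV$. Both are irreducible of dimension $\dim V$, so $C$
is not contained in $T^*_BV$. Then $C^\circ := C \setminus T^*_BV$ is a non-empty
open subset of $\Supp(E)$. By Proposition~\ref{prop:local}, every function $g$
with $(v,dg(v)) \in C^\circ$ is $E$-acyclic at $v$. This contradicts (S2).
\end{proof}

\section{Reflexivity of dual defective varieties}\label{sec:main}

In this section $X \subsetneq \PN$ is a projective variety, reduced and
irreducible, of dimension $n$ and dual defect $\delta$. Its conormal variety
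$C(X) \subset Q$ is irreducible of dimension $N-1$. For a smooth point $H$ of
$X^*$, let
\[
 \Pi_H := (\TT_HX^*)^{\perp} \subset \PN
\]
be the $\delta$-plane which is the fiber of $C(X^*)$ over $H$.

\begin{thm}[Main theorem]\label{thm:main}
Assume that $\delta>0$ and that $\dim (Z_H \cap \Sing X) \leq \delta-2$ for
general $H \in X^*$. Then $X$ is reflexive. In particular, $(X^*)^* = X$, the
morphism $C(X) \to X^*$ is separable, and its fiber over a general point $H$ is
scheme-theoretically the $\delta$-plane $\Pi_H$.
\end{thm}

The last assertions follow from $C(X) = C(X^*)$, since $C(X^*)$ is a projective
bundle over the smooth locus of $X^*$. In \S\ref{sec:complete} we treat the case
where $Z_H$ does not meet $\Sing X$. In \S\ref{sec:sections} we reduce the theorem
to that case.

\subsection{Contact loci contained in the smooth locus}\label{sec:complete}

\begin{prop}\label{prop:complete}
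Assume that $\delta>0$ and that $Z_H \cap \Sing X = \emptyset$ for general
$H \in X^*$. Then $X$ is reflexive.
\end{prop}

\begin{proof}
Regard the constant sheaf $\Lambda_X$ as an object of $D(\PN)$. By (S1), its
singular support over $\PN \setminus \Sing X$ is the conormal bundle of the smooth
locus of $X$. Hence $C(X)$ is an irreducible component of $\PSS(\Lambda_X)$, and
all other components lie in $\rho^{-1}(\Sing X)$.

Let $E := \Rad(\Lambda_X)$. By (S3), we have $\PSS(E) = \PSS(\Lambda_X)$ in $Q$.
Viewed as a component of $\PSS(E) \subset \PP(T^*\Pv)$, the variety $C(X)$ has
base $X^*$, whose codimension is $\delta+1 \geq 2$. By assumption, $C(X)$ meets no
other component over the generic point of $X^*$. Theorem~\ref{thm:purity} shows
that $C(X)$ is the closure of the projectivized conormal bundle of the smooth
locus of $X^*$. That is, $C(X) = C(X^*)$.
\end{proof}

\begin{rem}
If $X$ is smooth, then $E$ is locally constant outside $X^*$, so Zariski--Nagata
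purity applies to $E$ itself. The splitting in Proposition~\ref{prop:local} is
needed only for singular $X$.
\end{rem}

\subsection{Hyperplane sections}\label{sec:sections}

The behavior of duality under general hyperplane sections is classical (see
\cite{HK}). We prove the form we need, which does not presuppose reflexivity.

Assume that $\delta \geq 2$; then $n \geq 2$. Let $L \subset \PN$ be a general
hyperplane. By Bertini's theorem, $X' := X \cap L$ is a subvariety of $L$, and
$\Sing X' \subset \Sing X$. We set $C_L := C(X) \cap \rho^{-1}(L)$, and we use
primes for the objects attached to $X' \subset L$.

\begin{lem}\label{lem:section}
The set $C_L$ is irreducible and maps onto $X^*$. The map $H \mapsto H \cap L$ is
a finite birational morphism $X^* \to (X')^*$, so that $\delta(X') = \delta-1$.
For general $H \in X^*$, we have
\[
 Z'_{H \cap L} = Z_H \cap L \quad\text{as sets}, \qquad
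 \Pi'_{H \cap L} = \Pi_H \cap L .
\]
\end{lem}

\begin{proof}
As $L$ is general, $C_L$ has pure dimension $N-2$ and has no component over
$\Sing X$. So $C_L$ is the closure of a projective bundle over
$X' \setminus \Sing X$, and it is irreducible. It maps onto $X^*$ because contact
loci have positive dimension.

The map $\lambda: H \mapsto H \cap L$ is the linear projection of $\Pv$ from the
point $L$, and $L \notin X^*$. For $x \in X' \setminus \Sing X$, it sends the
hyperplanes containing $\TT_xX$ bijectively to the hyperplanes of $L$ containing
$\TT_xX' = \TT_xX \cap L$. Hence
\[
 C(X') = (\mathrm{id} \times \lambda)(C_L), \qquad (X')^* = \lambda(X^*).
\]

The morphism $\lambda|_{X^*}$ is finite. Fix a smooth point $H_0 \in X^*$. The
space $\TT_{H_0}X^*$ and the cone over $X^*$ with vertex $H_0$ both have dimension
less than $N$, so they do not contain the general point $L$. The fiber of
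$\lambda|_{X^*}$ through $H_0$ is then one reduced point, and $\lambda|_{X^*}$ is
birational onto its image.

Thus a general $H \in X^*$ is the only point of $X^*$ over $\lambda(H)$, which
gives the first equality. Moreover $\lambda$ maps $\TT_HX^*$ onto the tangent
space of $(X')^*$ at $\lambda(H)$, which gives the second.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use induction on $\delta$. For $\delta=1$, the hypothesis says that
$Z_H \cap \Sing X$ is empty, and Proposition~\ref{prop:complete} applies.

Let $\delta \geq 2$. By hypothesis, every component of
$C(X) \cap \rho^{-1}(\Sing X)$ which dominates $X^*$ has dimension at most
$\dim X^*+\delta-2$. Intersecting with $\rho^{-1}(L)$ for general $L$ lowers these
dimensions by one, or gives the empty set. By Lemma~\ref{lem:section}, we get
\[
 \dim (Z'_{H \cap L} \cap \Sing X') \leq \delta-3 = \delta(X')-2
\]
for general $H \in X^*$. So $X'$ is reflexive by induction, and
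\[
 Z_H \cap L = Z'_{H \cap L} = \Pi'_{H \cap L} \subset \Pi_H
\]
for general $H$. Since $C_L$ is irreducible and dominates $X^*$, this implies
$C_L \subset C(X^*)$.

As $L$ varies, the sets $C_L$ cover a dense subset of $C(X)$. Hence
$C(X) \subset C(X^*)$. Both are irreducible of dimension $N-1$, so they are equal.
\end{proof}

\subsection{The dual defect of non-reflexive varieties}

Recall that $X$ is \emph{strange} if some point of $\PN$ lies in $\TT_xX$ for all
smooth points $x \in X$.

\begin{cor}\label{cor:bound}
Let $s := \dim \Sing X$. If $X$ is not reflexive, then $\delta \leq s+1$. If
moreover $\delta = s+1 > 0$, then some $s$-dimensional component of $\Sing X$ is
contained in $\TT_xX$ for all smooth points $x$; in particular, $X$ is strange.
\end{cor}

\begin{proof}
If $\delta \geq s+2$, then Theorem~\ref{thm:main} applies and $X$ is reflexive.
Suppose that $\delta = s+1>0$ and that $X$ is not reflexive. By
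Theorem~\ref{thm:main}, the set $Z_H \cap \Sing X$ has dimension $s$ for general
$H$. So $H$ contains an $s$-dimensional component of $\Sing X$. There are finitely
many such components and $X^*$ is irreducible. Hence one of them lies in every
$H \in X^*$, and therefore in every $\TT_xX$.
\end{proof}

For instance, a variety with isolated singularities and $\delta>0$ is reflexive
or strange. The next two examples, in characteristic $p>0$, show that the
hypotheses cannot be weakened.

\begin{ex}\label{ex:cone}
Let $r \geq 1$ and $s \geq -1$, and let $X \subset \PP^{r+s+2}$ be defined by
\[
 x_0^{p+1} + \dots + x_{r+1}^{p+1} = 0 .
\]
This is the cone with vertex $\PP^s$ over a smooth Fermat hypersurface, so
$\dim \Sing X = s$. Its Gauss map is given by $(x_0^p:\dots:x_{r+1}^p)$. Hence
$\dim X^* = r$ and $\delta = s+1$. The Gauss map is inseparable, so $X$ is not
reflexive. Thus the bound in Corollary~\ref{cor:bound} is attained for every $s$.
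For $s \geq 0$, the contact locus meets $\Sing X$ in dimension $\delta-1$.
\end{ex}

\begin{ex}\label{ex:conic}
Let $X \subset \PP^3$ be the surface defined by
\[
 (x_0x_3-x_1^2)^p + x_1^{2p-1}x_2 = 0 .
\]
Its singular locus is $X \cap (x_1=0)$, and its Gauss map is $(0:-x_2:x_1:0)$. So
$X^*$ is a line and $\delta=1$. For general $c$, the contact locus of the plane
$x_2 = cx_1$ is the smooth conic $x_0x_3 = (1-c^{1/p})x_1^2$ in that plane. It meets
$\Sing X$ in two points. Thus even set-theoretic linearity can fail when the
contact locus meets $\Sing X$ in a divisor. Examples of this type go back to
Fukasawa \cite{Fukasawa}.
\end{ex}

\section{Applications}\label{sec:appl}

\subsection{Higher Gauss maps}

\begin{defn}\label{def:gauss}
For $n \leq m \leq N-1$, let $P_m \subset \mathbb{G}(m,\PN) \times X$ be the
closure of the set of pairs $(M,x)$ such that $x$ is a smooth point and
$\TT_xX \subset M$. The first projection $\gamma_m: P_m \to \mathbb{G}(m,\PN)$ is
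the \emph{$m$-th Gauss map} \cite[I, \S2]{Zak}. We denote by $\delta_m$ the
dimension of a general fiber of $P_m \to \gamma_m(P_m)$.
\end{defn}

The map $\gamma_n$ is identified with the ordinary Gauss map, and $\gamma_{N-1}$
with the projection $C(X) \to \Pv$.

\begin{cor}\label{cor:gauss}
Assume that $\delta_m \geq \dim \Sing X+2$ for some $m$. Then $X$ is reflexive,
and all Gauss maps $\gamma_n,\dots,\gamma_{N-1}$ are separable with linear general
fibers. In particular, if $X$ is smooth, then each $\gamma_m$ is either
generically finite onto its image, or separable with linear general fibers.
\end{cor}

\begin{proof}
The triples $(x,M,H)$ with $x$ a smooth point and $\TT_xX \subset M \subset H$ form
an irreducible variety, which dominates both $P_m$ and $C(X)$. For a general
triple, the fiber of $\gamma_m$ over $M$ is contained in $Z_H$ near $x$. Hence
$\delta \geq \delta_m$, and $X$ is reflexive by Corollary~\ref{cor:bound}. So
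$\gamma_{N-1}$ is separable. By \cite[Remark~2.3]{FI2}, separability of
$\gamma_{N-1}$ implies that of every $\gamma_m$. By \cite[Theorem~1.1]{FI2}, a
general fiber of a separable $\gamma_m$ is linear.
\end{proof}

\begin{rem}
Let $X$ be smooth and non-degenerate with $n<N-2$. Furukawa and Ito
\cite[Theorem~1.2]{FI2} proved that a separable $\gamma_{n+1}$ is birational,
unless $X$ is the Segre variety $\PP^1 \times \PP^{n-1} \subset \PP^{2n-1}$.
Together with Corollary~\ref{cor:gauss}, this shows that $\gamma_{n+1}$ is
generically finite for every other such $X$, in every characteristic.
\end{rem}

\subsection{The parity theorem}

Once reflexivity is known, the argument of Ein \cite[\S2]{Ein} applies. We include
it in order to cover characteristic two and singular varieties.

\begin{cor}\label{cor:parity}
Let $X$ satisfy the hypothesis of Theorem~\ref{thm:main}; for example, let $X$ be
smooth with $\delta>0$. Then $n-\delta = 2k$ for an integer $k$. A general line
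$l$ in a general contact locus lies in the smooth locus of $X$, and
\[
 -K_X \cdot l = \frac{n+\delta+2}{2}.
\]
These lines are free, and they cover a dense subset of $X$.
\end{cor}

\begin{proof}
Let $H$ be general, and let $Z := \Pi_H \setminus \Sing X$. The complement of $Z$
in $\Pi_H$ is empty or of codimension at least two. So a general line
$l \subset \Pi_H$ lies in $Z$. Such lines cover a dense subset of $X$.

Let $I$ be the ideal of $Z$ in the smooth locus of $X$, and let $\sN$ be its
normal bundle there, which has rank $n-\delta$. Let $f$ be a local equation of
$H \cap X$. By Theorem~\ref{thm:main}, the scheme-theoretic fiber of $C(X)$ over
$H$ is $\Pi_H$. Hence $I$ is generated by $f$ and its partial derivatives. As $Z$
is smooth and both $f$ and $df$ vanish along $Z$, we have $f \in I^2$. So the
partial derivatives generate $I/I^2$. This means that the homomorphism
\[
 \sN \longrightarrow \sN^{\vee} \otimes \sO(1)
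\]
given by the Hessian of $f$ is surjective, and hence is an isomorphism.

Taking degrees on $l$, we get $2\deg \sN|_l = n-\delta$. So $n-\delta=2k$ with
$k = \deg \sN|_l$, and $-K_X \cdot l = (\delta+1)+k$. Since $\sN$ is a subbundle of
$N_{Z/\PN} = \sO(1)^{\oplus (N-\delta)}$, the summands of $\sN|_l$ have degree at
most $1$. By the isomorphism above, they have degree at least $0$. Hence $l$ is
free.
\end{proof}

In particular, a smooth projective variety without free rational curves has a
hypersurface as its dual variety, in every projective embedding and in every
characteristic.

\subsection{Reflexivity and tame ramification}

Let $X$ be smooth. The groups $H^q(X \cap H,\Lambda)$ form local systems on
$\Pv \setminus X^*$. We say that they are \emph{tame} if they are tamely ramified
at every point of codimension one of $\Pv$. For $\delta>0$ this condition is empty.
So the following statement extends the smooth case of Theorem~\ref{thm:main} when
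$p \neq 2$. It is a cohomological counterpart of the Monge--Segre--Wallace
criterion.

\begin{prop}\label{prop:tame}
Let $X$ be smooth. If the local systems $H^q(X \cap H,\Lambda)$ are tame, then $X$
is reflexive. The converse holds if $p \neq 2$.
\end{prop}

\begin{proof}
By Theorem~\ref{thm:main}, we may assume that $\delta=0$. Let
$E := \Rad(\Lambda_X)$, so that $\PSS(E) = C(X)$ by (S1) and (S3).

Assume tameness. Take an open subset $V \subset \Pv$ such that $B := X^* \cap V$
is non-empty and smooth, and $E|_B$ is locally constant. Let $g$ be a function
near a closed point $v \in B$ with $dg(v) \notin T^*_BV$. Then $B$ is a smooth
relative divisor for $g$ near $v$. In this situation, the extension by zero of a
local system tamely ramified along $B$ has no vanishing cycles
\cite[XIII, 2.1.11]{SGA7}. Neither has $E|_B$. So $g$ is $E$-acyclic at $v$. By
(S2), the set $\Supp(E|_V)$ lies in the union of the zero section and $T^*_BV$.
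Hence $C(X) = C(X^*)$.

Conversely, let $X$ be reflexive and $p \neq 2$. We may assume that $p>0$. The
morphism $C(X) \to X^*$ is birational. So the hyperplane section over the generic
point of $X^*$ has exactly one singular point, which is a non-degenerate quadratic
singularity. By the Picard--Lefschetz theory \cite[XV]{SGA7}, the inertia group
acts on the vanishing cycles through a character of order at most two. The wild
inertia group is a pro-$p$ group with $p$ odd, so it acts trivially on the
vanishing cycles. It therefore acts unipotently on the cohomology of the geometric
generic fiber. Since $p \neq \ell$, this action is trivial.
\end{proof}

\end{document}
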